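# Mirror symmetry of Hodge numbers for Calabi–Yau complete intersections in flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Batyrev, Ciocan-Fontanine, Kim and van Straten proposed mirrors for Calabi–Yau complete intersections in Grassmannians and type A partial flag varieties. We prove, in every dimension, that these mirrors have Calabi–Yau compactifications with the predicted stringy Hodge numbers. Using Rietsch's potential, we prove the same for the anticanonical hypersurface in every $G/P$ and for every Calabi–Yau complete intersection in every $G/B$. In these cases no reflexive polytope is needed. The main tool is an exact formula for the oscillatory integral of the potential over a non-archimedean local field.

## 1. Introduction

Let $X=G/P$ be an $n$-dimensional flag variety of a complex semisimple group, and write $-K_X=\lambda_1+\dots+\lambda_k$ with each $\lambda_b\in\operatorname{Pic}X$ nef. Let $Y$ be the intersection of general divisors $Y_b\in|\lambda_b|$. It is smooth of dimension $d=n-k$ and has trivial canonical bundle. We allow $\lambda_b=0$, and we allow varieties to be empty or disconnected.

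Write $E$ for the Hodge–Deligne polynomial and $E_{st}$ for the stringy $E$-function [Ba]. A mirror $Z$ of $Y$ should satisfy
$$E_{st}(Z;u,v)=(-u)^dE(Y;u^{-1},v),\qquad\text{that is,}\qquad h^{i,j}_{st}(Z)=h^{d-i,j}(Y).\tag{1}$$

### Previous results

Batyrev and Borisov [BB] proved (1) for nef complete intersections in Gorenstein toric Fano varieties. Harder and Lee [HL] generalized their theorem within toric geometry.

For $X$ of type A, Batyrev, Ciocan-Fontanine, Kim and van Straten [BCKS1, BCKS2] constructed conjectural mirrors from a reflexive toric degeneration of $X$. They checked (1) for threefold examples using conifold transitions. The theorem of [BB] does not apply to these mirrors, because their equations are degenerate. It computes the Hodge numbers of a different pair. For the quartic in $\mathrm{Gr}(2,4)$, for example, it gives $(h^{1,1},h^{2,1})=(2,86)$ instead of $(1,89)$.

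Rusinko [Ru] studied the corresponding construction for string polytopes. Steinert [S] showed that anticanonical Newton–Okounkov polytopes of $G/P$ with finitely generated saturated semigroup have lattice duals. He also showed that they need not be reflexive.

Rietsch [Ri] defined a mirror potential for every $G/P$. Its $D$-module was identified with the quantum connection in [MR, LT], and in general by Chow [Ch]. For minuscule $G/P$, its irregular Hodge numbers were computed in [QSS]. These results concern the cohomology of $X$ and do not account for the vanishing cohomology of $Y$. To my knowledge, for non-toric $X$, (1) was known for these mirrors only in examples.

### Results

We treat two families, defined precisely in §2.

**(I) Any Lie type.** Rietsch's potential is a function $\sum_{\gamma\in J}c_\gamma W_\gamma$ on an affine open subset $M$ of the Langlands dual flag variety. Each $\gamma$ has a nef class $\delta_\gamma$, and $\sum\delta_\gamma=-K_X$. For a partition $J=J_1\sqcup\dots\sqcup J_k$, put $\lambda_b=\sum_{J_b}\delta_\gamma$ and $f_b=\sum_{J_b}c_\gamma W_\gamma$. This includes $k=1$ for every $G/P$, and every nef decomposition for $G/B$.

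**(II) Type A.** The nef decomposition is arbitrary, and $f_1,\dots,f_k$ are the Laurent polynomials of [BCKS1, BCKS2].

Let $Z^\circ=\{f_1=\dots=f_k=1\}$. Let $Z$ be the normalization of its closure in the dual flag variety in case (I), or in the Batyrev–Borisov dual toric variety in case (II).

**Theorem A.** *In both cases, for general coefficients, $Z$ is a projective variety of dimension $d$ with canonical Gorenstein singularities and trivial canonical bundle, and (1) holds.*

In particular, any crepant resolution of $Z$ has the Hodge numbers mirror to those of $Y$. We do not assert that a smooth crepant resolution exists.

The proof rests on the following formula. Let $F=\mathbb F_q((t))$ and $R=\mathbb F_q[[t]]$, with characteristic large in terms of $G$. Fix a nontrivial character $\psi_0$ of $\mathbb F_q$ and put $\psi(\sum x_it^i)=\psi_0(x_0)$. For a smooth projective complex variety $V$, put
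$$\chi(V,\mu;y)=\sum_i(-y)^i\chi(V,\Omega^i_V(\mu)).$$
For a nef class $\mu$, let $X\to X_\mu$ be the associated contraction and let $X^\mu$ be its fibre.

Write $a\cdot W=\sum a_\gamma W_\gamma$, and let $\omega$ be the natural volume form on $M$. For $a\in(\mathbb F_q^\times)^J$, the sum $\sum_{z\in M(\mathbb F_q)}\psi_0(a\cdot W(z))$ depends only on $[a]=\prod a_\gamma^{\delta_\gamma}\in\operatorname{Pic}X\otimes\mathbb F_q^\times$. Call it $\kappa_X([a])$.

**Theorem B.** *Let $a\in(F^\times)^J$ have leading coefficients $\bar a$, and suppose that $\mu=\sum\operatorname{val}(a_\gamma)\delta_\gamma$ is nef. Then $\{z\in M(F):a\cdot W(z)\in R\}$ has volume at most $C(1+|\mu|)^n$, where $C$ depends only on $X$ and $q$, and*
$$K(a):=\int_{a\cdot W\in R}\psi(a\cdot W)\,|\omega|=(-1)^{\dim X_\mu}\,q^{-n}\,\chi(X_\mu,\mu;q)\;\kappa_{X^\mu}\big([\bar a]|_{X^\mu}\big).\tag{2}$$

For ample $\mu$ the last factor is $1$. For example, if $X=\mathbb P^1$ and $\mu\ge1$, then $K(a)=(\mu-1)-(\mu+1)/q$.

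We also obtain, for every $G/P$, the Hodge number prediction of Katzarkov–Kontsevich–Pantev [KKP] in its formulation through relative cohomology (compare [Ha]).

**Corollary C.** *For general $a$, the group $H^i(M,\{a\cdot W=1\};\mathbb C)$ vanishes for $i\ne n$, and $\dim\operatorname{Gr}_F^jH^n(M,\{a\cdot W=1\})=b_{2j}(X)$ for all $j$.*

Section 3 proves Theorem B. In §4, Fourier inversion converts it into a formula for $E_{st}(Z)$ and a proof of (1) at $v=1$. Section 5 bounds the weights of the unknown terms in that formula. Poincaré duality then determines them in §6. The use of $p$-adic volumes to compare Hodge numbers goes back to Batyrev and Ito; see also [GWZ].

## 2. The mirror families

### 2.1 Rietsch's potential

Let $H$ be the split adjoint group over $\mathbb Z$ of type dual to $G$. Fix a Borel subgroup $TN$ with simple roots $\Pi$. Let $L\supset T$ be the Levi subgroup corresponding to $P$, with simple roots $\Pi_L$ and longest Weyl group element $w_L$. Write $N=N_LU$, where $LU$ and $LU^-$ are opposite parabolic subgroups.

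The group $N'=N_LU^-$ is another maximal unipotent subgroup. Its simple roots are
$$\Pi'=\Pi_L\cup\{-w_L\alpha:\alpha\in\Pi\smallsetminus\Pi_L\}.$$
Put $J=\Pi\cup\Pi'$. Let $\chi_\gamma$ denote the simple root coordinates on $N$ and on $N'$. We set $\chi_\gamma=0$ on a group for which $\gamma$ is not a simple root.

Let $\mathcal B$ be the full flag variety of $H$. Let $O=Nz_0$ and $O'=N'z_0'$ be the open orbits, with $z_0,z_0'$ fixed by $T$. Define
$$M=(O\cap O')/N_L\cong Uz_0\cap O',\qquad W_\gamma(z)=\chi_\gamma(g)-\chi_\gamma(g')\quad\text{for }z=gz_0=g'z_0'.$$
Thus $M$ is an affine open subset of $U\subset H/LU^-$. Up to sign conventions, $a\cdot W$ is the potential of [Ri], via $z\mapsto g^{-1}g'\dot w_L\dot w_0$.

Let $\Delta_\gamma$ ($\gamma\in\Pi$) and $\Delta'_\gamma$ ($\gamma\in\Pi'$) be equations of the Schubert divisors complementary to $O$ and to $O'$. Then $\Delta_\gamma\chi_\gamma(g)$ and $\Delta'_\gamma\chi_\gamma(g')$ are regular sections on $\mathcal B$. The products $\Delta=\prod\Delta_\gamma$ and $\Delta'=\prod\Delta'_\gamma$ are sections of $-\frac12K_{\mathcal B}$, and the invariant forms satisfy $dg'=\pm(\Delta/\Delta')^2dg$. With $du$ the invariant form on $U$, put
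$$\omega=(\Delta/\Delta')\,du.$$
So $|\omega|$ is the quotient of $|dg|^{1/2}|dg'|^{1/2}$ by Haar measure on $N_L$. The torus $T$ acts on $M$ and preserves $\omega$, and $W_\gamma$ has weight $\gamma$.

Identify $\operatorname{Pic}X$ with the coweights of $T$ orthogonal to $\Pi_L$. Nef classes correspond to dominant coweights. For $m\in\mathbb R^J$, define real coweights $p(m)$ and $p'(m)$ by
$$\langle\gamma,p(m)\rangle=m_\gamma\ \ (\gamma\in\Pi),\qquad\langle\gamma,p'(m)\rangle=m_\gamma\ \ (\gamma\in\Pi').$$
Define $\delta_\gamma$ by $p(m)-p'(m)=\sum m_\gamma\delta_\gamma$. Then $\sum\delta_\gamma=\rho^\vee+w_L\rho^\vee=-K_X$, and the sequence
$$0\to X_*(T)\to\mathbb Z^J\to\operatorname{Pic}X\to0$$
is exact. Hence, over any field, $(M,\omega,a\cdot W)$ depends up to isomorphism only on $[a]$.

For $\alpha\in\Pi\smallsetminus\Pi_L$ there is a relation $\alpha+\sum_{\beta\in\Pi_L}n_\beta\beta+(-w_L\alpha)=0$ with $n_\beta\ge0$. The number $\langle\alpha,\delta_\gamma\rangle$ is the coefficient of $\gamma$ in this relation. So $\delta_\gamma$ is nef.

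For nef $\mu$, the fibre $X^\mu$ corresponds to $L\subset L_\mu$, where $L_\mu$ is the centralizer of $\mu$. The same relation shows that $\delta_\gamma|_{X^\mu}$ is the class $\delta_\gamma$ of $X^\mu$ if $\gamma$ is a root of $L_\mu$, and is zero otherwise.

### 2.2 The two families

In each case we have a smooth affine variety $M'$ with a volume form $\omega$, a normal projective compactification $\overline M$, and a torus $\mathcal C$ of coefficients.

In case (I), take $M'=M$, $\overline M=H/LU^-$ and $\mathcal C=\mathbb G_m^J$.

In case (II), it suffices to describe $H=\mathrm{PGL}_m$ and then take products. Let $0=n_0<\dots<n_{l+1}=m$ delimit the blocks of $L$. List the coordinate covectors in two ways:
$$(\sigma_1,\sigma_2,\dots)=(e^*_{n_1},\dots,e_1^*,\,e^*_{n_2},\dots,e^*_{n_1+1},\dots),\qquad\tau_j=e^*_{m+1-j}.$$
The *ladder* $\Lambda$ consists of the cells $(i,j)$ with $i,j\ge1$ for which $\sigma_1,\dots,\sigma_i,\tau_1,\dots,\tau_j$ are distinct. The *stars* are the cells $(n_{h-1}+1,\,m-n_h+1)$ for $1\le h\le l+1$.

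Let $M'=\mathbb G_m^\Lambda$, with coordinates $x_{ij}$ and $\omega=\bigwedge d\log x_{ij}$. Put $x_{ij}=1$ at the stars. The *arrows* are the monomials $x_{i+1,j}/x_{ij}$ and $x_{ij}/x_{i,j+1}$ for which $(i,j)\in\Lambda$ and the other cell is in $\Lambda$ or is a star. The torus $\mathcal C$ consists of coefficients on the arrows such that the two paths around each square have equal products.

A *strip* is the set of arrows between two consecutive rows or two consecutive columns. The $n_{h+1}-n_{h-1}$ strips between stars $h$ and $h+1$ are assigned the $h$-th Plücker class. Every nef decomposition of $-K_X$ is obtained by distributing the strips into $k$ parts. Let $f_b$ be the sum of the arrows in part $b$, with their coefficients. Let $\nabla_b$ be the Newton polytope of $1-f_b$, and let $\overline M$ be the toric variety of $\sum\nabla_b$. This is the construction of [BCKS1, §4] and [BCKS2, §5].

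In both cases, $s\in\mathbb G_m^k$ acts on $\mathcal C$ by multiplying $f_b$ by $s_b$.

**Proposition 2.1.**

(a) *There is a dominant map $\zeta:\mathcal C\to\operatorname{Pic}X\otimes\mathbb G_m$, monomial up to signs, with $\zeta(sc)=\zeta(c)\prod s_b^{\lambda_b}$. Over any field, $(M',\omega,\sum f_b)$ is birational to $(M,\pm\omega,a\cdot W)$ whenever $[a]=\zeta(c)$.*

(b) *There are effective Cartier divisors $D_b$ on $\overline M$, supported outside $M'$, with $\operatorname{div}\omega=-\sum D_b$ and $f_b\in H^0(\overline M,\mathcal O(D_b))$.*

*Proof in case (I).* For (a), take $\zeta(c)=[c]$.

For (b), the closure $S$ of $Uz_0$ is a Schubert variety for the stabilizer of $z_0'$, and it maps birationally onto $\overline M$. Ramanathan's formula [Br, §2.2] says that $K_S=-\partial S+\frac12K_{\mathcal B}|_S$. The components of $\partial S$ freely generate the class group, so $\operatorname{div}_S(\Delta\,du)=-\partial S$. Thus
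$$\operatorname{div}_S\omega=-\partial S-\sum_{\gamma\in\Pi'}\operatorname{div}_S\Delta'_\gamma.$$
Push this forward to the smooth variety $\overline M$. The divisor $\partial S$ becomes the sum of the Schubert divisors $D_\gamma$, for $\gamma\in\Pi\smallsetminus\Pi_L$. For $\gamma\in\Pi'$, let $D_\gamma$ be the image of $\operatorname{div}_S\Delta'_\gamma$. Then $W_\gamma\in H^0(\mathcal O(D_\gamma))$ for every $\gamma$, and we take $D_b=\sum_{J_b}D_\gamma$.

*Proof in case (II).* By [BCKS2, §§2–3], the parts form a nef-partition of a reflexive polytope. So $\sum\nabla_b$ is reflexive [Bo], and the divisors with polytopes $\nabla_b$ satisfy (b).

Part (a) is known for complete flags [Ri] and Grassmannians [MR]. We give a general proof, using coordinates of the kind in [GS]. For a general flag $z=(z_1\subset z_2\subset\cdots)$, consider the lines
$$\ell_{ij}=z_{i+j-1}\cap\ker(\sigma_1,\dots,\sigma_{i-1},\tau_1,\dots,\tau_{j-1}).$$
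Let $x_{ij}$, $r_{ij}$ and $r'_{ij}$ be the values on $\ell_{ij}$ of $\sigma_i/\tau_j$, $\tau_{j+1}/\tau_j$ and $\sigma_{i+1}/\sigma_i$. The $r_{1j}$ are the coordinates $\chi_\gamma(g)$, and the $r'_{i1}$ are the coordinates $\chi_\gamma(g')$.

For $(i,j)\in\Lambda$ we have $\ell_{ij}\subset\ell_{i+1,j}\oplus\ell_{i,j+1}$. Decomposing a vector accordingly gives
$$r_{ij}=r_{i+1,j}+x_{ij}/x_{i,j+1},\qquad r'_{ij}=r'_{i,j+1}+x_{i+1,j}/x_{ij}.$$
Here $x=1$ at a star, and a ratio that is not an arrow vanishes.

Sum these identities along a column or a row. The remaining term is evaluated on a line contained in one block of $L$. It vanishes if $\gamma\notin\Pi_L$. If $\gamma\in\Pi_L$, the row and the column give the same line and the same remaining term, so these terms cancel in $W_\gamma$. Hence $W_\gamma$ is the sum over a column strip minus the sum over a row strip, where one of the two may be absent.

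For $z=uz_0$ with $u\in U$, the function $x_{ij}$ equals the entry of $u$ in row $\sigma_i$ and column $m+1-j$, plus a rational function of the entries to its left and of the rows $\sigma_1,\dots,\sigma_{i-1}$. So $(x_{ij}):M\dashrightarrow M'$ is birational, and $\bigwedge dx_{ij}=\pm du$.

Let $\Delta(i,j)$ be the Plücker coordinate indexed by $\sigma_1,\dots,\sigma_i,\tau_1,\dots,\tau_j$. Then $x_{ij}=\pm\Delta(i,j-1)/\Delta(i-1,j)$. The product over the antidiagonal $i+j-1=s$ telescopes to $\pm\Delta(s,0)/\Delta(0,s)$, because the index sets at the two ends of each gap in the antidiagonal coincide. Thus $\prod x_{ij}=\pm\Delta'/\Delta$, and the two volume forms agree up to sign.

Finally, the coefficient vector of $a\cdot W$ lies in $\mathcal C$. Its products along paths between consecutive stars are, up to fixed signs, the coordinates of $[a]$. Define $\zeta$ by these signed products. Two elements of $\mathcal C$ with the same products differ by a translation of $M'$. ∎

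For $A\subset[k]=\{1,\dots,k\}$, write $X_A$ and $X^A$ for the base and fibre associated with $\sum_{b\in A}\lambda_b$. If $A\ne[k]$, then $(\lambda_b|_{X^A})_{b\notin A}$ is a decomposition of $-K_{X^A}$ of the same kind, (I) or (II). In case (I), any roots of the fibre that belong to parts $b\in A$ have class zero there and can be put in any part.

## 3. Proof of Theorem B

Write $\mathfrak h,\mathfrak l,\mathfrak u,\dots$ for the Lie algebras, and identify $\mathfrak h$ with its dual by the Killing form.

**Lemma 3.1.** *In zero or large characteristic, let $f=\sum_{\gamma\in\Pi}f_\gamma$ with $0\ne f_\gamma\in\mathfrak h_{-\gamma}$. For $g\in N$, we have $\operatorname{Ad}(g)f\perp\mathfrak u^-$ if and only if $g\in N_L$.*

*Proof.* The condition says that $f$ lies in the parabolic subalgebra $\operatorname{Ad}(g^{-1})(\mathfrak l+\mathfrak u^-)$. A regular nilpotent element lies in a unique Borel subalgebra, so this parabolic contains the negative Borel subalgebra. Hence $g\in N\cap LU^-=N_L$. The converse is clear. ∎

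The same statement holds with $(N,\Pi,\mathfrak u^-)$ replaced by $(N',\Pi',\mathfrak u)$.

### 3.1 Localization

Fix $a$ as in Theorem B. Let $\psi_a$ and $\psi_a'$ be the characters $\psi(\sum a_\gamma\chi_\gamma)$ of $N(F)$ and $N'(F)$. They agree on $N_L(F)$.

For a real coweight $p$ and $s\ge0$, let $H_{p,s}$ be the Moy–Prasad group [MP]. It is generated by the root elements $x_\alpha(\xi)$ with $\operatorname{val}\xi+\langle\alpha,p\rangle\ge s$ and the congruence subgroup of $T(R)$ of level $\lceil s\rceil$. Put $H_{p,s+}=\bigcup_{s'>s}H_{p,s'}$.

For $r\ge0$, let $p=p(m)$ and $p'=p'(m)$, where $m_\gamma=\operatorname{val}a_\gamma+r$. Then
$$p-p'=\mu-rK_X.\tag{3}$$
Put $C_r=N(F)\cap H_{p,0}$ and $C'_r=N'(F)\cap H_{p',0}$. These groups have the same intersection $C_r^L$ with $N_L(F)$. The sets
$$M_r(a)=(C_rz_0\cap C'_rz_0')/C_r^L$$
are compact and open in $M(F)$, and they increase to $M(F)$. They depend only on the valuations of $a$, and $M_r(ta)=M_{r+1}(a)$.

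The group $H(F)$ acts unitarily on half-densities on $\mathcal B(F)$. Let $\phi_r$ equal $\psi_a(g)|dg|^{1/2}$ on $C_rz_0$ and zero elsewhere. Define $\phi'_r$ similarly. Then
$$I_r(a):=\int_{M_r(a)}\psi(a\cdot W)|\omega|=\frac{\langle\phi_r,\phi_r'\rangle}{\operatorname{vol}C_r^L}.$$

**Proposition 3.2.** *$I_r(a)$ is independent of $r\ge0$.*

The proof adapts the approximation of Whittaker functionals by Rodier and by Mœglin–Waldspurger [MW].

*Proof.* The function $I_r$ is a right-continuous step function with discrete jumps. Fix $r>0$, and use the subscript $-$ for $r-\epsilon$ with $\epsilon$ small. Thus $C_-=N(F)\cap H_{p,0+}$. We must show that $I_r=I_-$.

Taking leading coefficients identifies $H_{p,r}/H_{p,r+}$ with
$$\mathfrak h_{[r]}=\bigoplus_{\langle\alpha,p\rangle\in r+\mathbb Z}\mathfrak h_\alpha(\mathbb F_q),$$
where $\alpha$ runs over the roots and $0$. It also gives an embedding $g\mapsto\bar g$ of $C_r/C_-$ into $N(\mathbb F_q)$. Conjugation by $g$ becomes $\operatorname{Ad}(\bar g)$, which preserves this $\mathbb R/\mathbb Z$-grading of $\mathfrak h$.

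Let $\theta$ be the character of $H_{p,r}/H_{p,r+}$ that equals $\psi_a$ on the positive root part and is trivial on the rest. It corresponds to an element $f\in\mathfrak h_{[-r]}$ as in Lemma 3.1.

By the Iwahori factorization, $C_-z_0=H_{p,0+}z_0$. The measure $|dg|$ on this orbit is $H_{p,0+}$-invariant, by uniqueness of the $C_-$-invariant measure. Also $[H_{p,0+},H_{p,r}]\subset H_{p,r+}$. It follows that $H_{p,r}$ acts on $\phi_-$ by $\theta^{-1}$. Now
$$\phi_r=\sum_{g\in C_r/C_-}\psi_a(g)\,g\phi_-,$$
and $H_{p,r}$ acts on $g\phi_-$ by the inverse of the character corresponding to $\operatorname{Ad}(\bar g)f$. The same statements hold with primes.

Suppose that $\langle g\phi_-,g'\phi'_-\rangle\ne0$. Then the two characters agree on $H_{p,r}\cap H_{p',r}$. The class (3) is ample, so $U^-\cap H_{p,r}\subset H_{p',r+}$. Therefore $\operatorname{Ad}(\bar g)f$ is orthogonal to $\mathfrak u^-\cap\mathfrak h_{[r]}$, and hence, by the grading, to $\mathfrak u^-$. Lemma 3.1 gives $\bar g\in N_L$. Symmetrically, $\bar g'\in N_L$.

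Next, $L\cap H_{p,r}=L\cap H_{p',r}$. This gives $\operatorname{Ad}(\bar g)f_L=\operatorname{Ad}(\bar g')f_L$, where $f_L$ is the common $\mathfrak l$-component of $f$ and $f'$. The element $f_L$ lies in a unique Borel subalgebra of $\mathfrak l$, which is opposite to $N_L$. So $\bar g=\bar g'$.

Thus only the terms with $g=g'\in C_r^L/C_-^L$ contribute to $\langle\phi_r,\phi_r'\rangle$. By unitarity, each contributes $\langle\phi_-,\phi'_-\rangle$. Hence $I_r=I_-$. ∎

### 3.2 Evaluation

Identify the half-densities invariant under the first congruence subgroup of $H(R)$ with functions on $\mathcal B(\mathbb F_q)$. The inner product becomes $q^{-\nu}\sum\phi\overline{\phi'}$, where $\nu=\dim\mathcal B$.

Let $\phi^+=1$, and let $\phi^-$ equal $(-q)^{-i}$ on each $N$-orbit of dimension $i$. These Iwahori-fixed vectors span the trivial and sign representations of the finite Hecke algebra. Let $\mathsf w$ and $\mathsf w_\mu$ be the Poincaré polynomials of the Weyl groups of $H$ and $L_\mu$. Let $\rho$ be half the sum of the positive roots of $H$. We have
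$$q^{\langle\rho,\mu\rangle}\frac{\langle\phi^\pm,t^\mu\phi^\pm\rangle}{\langle\phi^\pm,\phi^\pm\rangle}=\frac{\mathsf w_\mu(q^{\mp1})}{\mathsf w(q^{\mp1})}\,\chi(X_\mu,\mu;q^{\mp1}).\tag{4}$$

To see this, let $\mathbf e_\pm$ be the two idempotents, $\Theta_\mu$ the Bernstein element, and $P_\mu$ the Hall–Littlewood polynomial. Macdonald's formula in the affine Hecke algebra [NR, §2] is
$$\mathbf e_+\Theta_\mu\mathbf e_+=\frac{\mathsf w_\mu(q^{-1})}{\mathsf w(q^{-1})}P_\mu(\Theta;q^{-1})\,\mathbf e_+.$$
The automorphism $q^{1/2}\mapsto-q^{-1/2}$ of the Bernstein presentation gives the same formula for $\mathbf e_-$, with $q$ in place of $q^{-1}$. Half-densities form the normalized induction of the trivial character, so the centre acts by evaluation at $\Theta=1$. Finally, $P_\mu(1;y)=\chi(X_\mu,\mu;y)$ by the Atiyah–Bott fixed point formula.

**Proposition 3.3.** *$I_0(a)$ equals the right side of (2). Moreover, $\operatorname{vol}M_r(a)$ grows at most polynomially in $r$.*

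*Proof.* Translating by $T(F)$, we may assume that $a_\gamma$ is a unit for $\gamma\in\Pi$. Then
$$I_0(a)=q^{\langle\rho,\mu\rangle}\langle\phi,t^\mu\phi'\rangle,$$
where $\phi,\phi'$ are the functions $\psi_0(\sum\bar a_\gamma\chi_\gamma)$ on $O(\mathbb F_q)$ and $O'(\mathbb F_q)$, extended by zero.

The same identity with $|\phi|,|\phi'|\le\phi^+$ bounds $\operatorname{vol}M_0(a)$ by means of (4). Applying this to $t^ra$, for integers $r\ge1$, proves the second assertion.

The functions $\phi$, $\phi'$ and $\phi^-$ sum to zero on the fibres of every minimal projection of $\mathcal B$. They therefore lie in the Steinberg representation $\mathrm{St}$ of $H(\mathbb F_q)$.

Let $L_\mu U_\mu^\pm$ be the opposite parabolic subgroups defined by $\mu$. Let $\operatorname{res}_\pm$ be restriction of functions to the closed orbit of $L_\mu U^\pm_\mu$, identified with the flag variety of $L_\mu$. This map identifies the $U_\mu^\pm$-coinvariants of $\mathrm{St}$ with the irreducible Steinberg representation of $L_\mu(\mathbb F_q)$.

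The form $\langle\phi_1,t^\mu\phi_2\rangle$ on $\mathrm{St}$ is invariant under $U^-_\mu(\mathbb F_q)$ in the first variable, since $t^{-\mu}U_\mu^-(R)t^\mu$ lies in the first congruence subgroup. It is likewise invariant under $U^+_\mu(\mathbb F_q)$ in the second variable, and under $L_\mu(\mathbb F_q)$ acting diagonally. By Schur's lemma, there is a constant $c_\mu$ with
$$q^{\langle\rho,\mu\rangle}\langle\phi_1,t^\mu\phi_2\rangle=c_\mu\sum\operatorname{res}_-\phi_1\cdot\overline{\operatorname{res}_+\phi_2}.$$

Put $j=\dim X_\mu$ and take $\phi_1=\phi_2=\phi^-$. The sum is $(-q)^{-j}\mathsf w_\mu(q^{-1})$, and $\langle\phi^-,\phi^-\rangle=q^{-\nu}\mathsf w(q^{-1})$. So (4) gives
$$c_\mu=(-1)^jq^{-\nu}\chi(X_\mu,\mu;q).$$
For $(\phi_1,\phi_2)=(\phi,\phi')$, the sum is $|N_L(\mathbb F_q)|\,\kappa_{X^\mu}([\bar a]|_{X^\mu})$. Since $|N_L(\mathbb F_q)|=q^{\nu-n}$, the result follows. ∎

*Proof of Theorem B.* For an integer $r$,
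$$\operatorname{vol}\big(M_r(a)\cap\{a\cdot W\in R\}\big)=\int_R\int_{M_r(a)}\psi(tsa\cdot W)\,|\omega|\,ds.$$
If $\operatorname{val}(ts)\le r$, the inner integral is $I_0(tsa)$, by Proposition 3.2. The remaining $s$ contribute at most $q^{-r}\operatorname{vol}M_r(a)$, which tends to zero. Hence
$$\operatorname{vol}\{a\cdot W\in R\}=\int_RI_0(tsa)\,ds.$$
Proposition 3.3 and Riemann–Roch now give the stated bound.

The average of $\psi(sy)$ over $s\in1+tR$ is $\psi(y)1_R(y)$. So the integral of $\psi(a\cdot W)$ over $M_r(a)\cap\{a\cdot W\in R\}$ is the average of $I_r(sa)$ over these $s$. Each $I_r(sa)$ equals $I_0(a)$, by Propositions 3.2 and 3.3. Letting $r\to\infty$ gives $K(a)=I_0(a)$. ∎

## 4. The geometry of the mirror

For smooth transversal hypersurfaces $V_1,\dots,V_l$ in a smooth variety $V$, put
$$\langle V;V_1,\dots,V_l\rangle=\sum_{B\subset[l]}(-1)^{l-|B|}(uv)^{|B|}E\Big(\bigcap_{b\in B}V_b\Big).$$
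For $b\in A$, the divisor $Y_b$ is pulled back from $X_A$. Put $T_A=\langle X_A;(Y_b)_{b\in A}\rangle$.

### 4.1 Fourier inversion

For $c\in\mathcal C(R)$ and $m\ge0$, define
$$\beta(m)=\operatorname{vol}\{z\in M'(F):t^mf_b(z)\in1+tR\text{ for all }b\},$$
$$N_A(q)=\sum_{s\in(\mathbb F_q^\times)^{[k]\smallsetminus A}}\psi_0\Big(-\sum s_b\Big)\,\kappa_{X^A}\Big(\big(\zeta(\bar c)\textstyle\prod s_b^{\lambda_b}\big)\big|_{X^A}\Big).$$

**Proposition 4.1.** *The volumes $\beta(m)$ are finite, and*
$$q^{n+k}\beta(0)=\sum_{A\subset[k]}(-1)^{\dim X_A+|A|}\,T_A(q,1)\,N_A(q),\tag{5}$$
$$q^n\beta(m)=(-1)^d\chi(Y,-mK_X;q)\qquad(m\ge1).\tag{6}$$

*Proof.* The indicator function of the set is
$$\int_{R^k}\psi\Big(-\sum s_b\Big)\psi\Big(t^m\sum s_bf_b\Big)ds.$$
Averaging over scalings of $s$ by $1+tR$ inserts the factor $1_R(t^m\sum s_bf_b)$. By Proposition 2.1(a) and the volume bound in Theorem B, the resulting integral over $R^k\times M'(F)$ converges absolutely. Regarding $K$ as a function of $[a]$, we get
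$$\beta(m)=\int_{R^k}\psi\Big(-\sum s_b\Big)\,K\big(\zeta(t^msc)\big)\,ds.\tag{7}$$

In real $K$-theory, put $\varepsilon_b=(e^{\lambda_b}-1)/(e^{\lambda_b}-q)$, where $e^\lambda=[\mathcal O(\lambda)]$. Since $e^{\lambda_b}-1$ is nilpotent,
$$\sum_{j\ge1}(q-1)q^{-j}e^{j\lambda_b}=1-q\varepsilon_b.$$
By the Koszul and conormal sequences, inserting the factor $\varepsilon_b$ into $\chi(V,\mu;q)$ replaces $V$ by $V\cap Y_b$.

For $m=0$, split (7) according to $A=\{b:\operatorname{val}s_b\ge1\}$ and apply (2). After multiplication by $q^k$, each $b\in A$ contributes the factor $1-q\varepsilon_b$ on $X_A$. The other variables give $N_A(q)$. This proves (5).

For $m\ge1$, the class $\mu$ is always ample. Since $\int_{R^\times}\psi(-s)\,ds=-q^{-1}$, each $b$ contributes $-q^{-1}+q^{-1}(1-q\varepsilon_b)=-\varepsilon_b$. This proves (6). ∎

### 4.2 The Calabi–Yau property

By generic smoothness, $Z^\circ$ is smooth of dimension $d$ for general $c$. It carries the nowhere vanishing form $\omega_Z=\omega/\bigwedge d\log f_b$.

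Over the function field of $\mathcal C$, choose a smooth projective compactification $\widetilde Z$ of $Z^\circ$ that maps to $\overline M$ and has simple normal crossing boundary $\bigcup F_j$. Write $\operatorname{div}\omega_Z=\sum(d_j-1)F_j$, and let $F_I^\circ$ be the open strata. Spread these data out over a dense open subset of $\mathcal C_{\mathbb Z}$.

From now on, $c$ is a general rational point and the characteristic is large. The fibres of $(f_b)$ over $(1+tR)^k$ are members of this family with the same reduction. Integration over residue discs shows two things.

First, if some $d_j\le0$, then $\beta(0)=\infty$ whenever $F_j^\circ(\mathbb F_q)\neq\emptyset$. So all $d_j\ge1$, by Proposition 4.1.

Second,
$$q^n\beta(0)=\sum_I\#F_I^\circ(\mathbb F_q)\prod_{j\in I}\frac{q-1}{q^{d_j}-1}.\tag{8}$$

**Proposition 4.2.** *For general $c$, the variety $Z$ has canonical Gorenstein singularities, and $\omega_Z$ trivializes $K_Z$.*

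*Proof.* Let $Z_i$ be the normalization of the closure of $\{f_1=\dots=f_i=1\}$, and let $\omega_i$ be its residue form. We claim that
$$\operatorname{div}\omega_i\le-\sum_{b>i}D_b|_{Z_i}.$$
For $i=0$ this is Proposition 2.1(b). Given the claim for $i$, we have on $Z_i$
$$\operatorname{div}\big(\omega_i/(f_{i+1}-1)\big)=-S-D-\sum_{b>i+1}D_b.$$
Here $S$ is the closure of the next complete intersection, and $D\ge0$ is supported on the boundary. In particular, $K_{Z_i}+S+D$ is Cartier. The different of $D$ on the normalization $Z_{i+1}$ of $S$ is effective [Ko, §4.1]. Adjunction gives the claim for $i+1$.

Thus $\operatorname{div}\omega_Z\le0$ on $Z$. We have also shown that $\omega_Z$ is regular on the resolution $\widetilde Z$. So its divisor on $Z$ is zero, and all discrepancies are nonnegative. ∎

By definition, $E_{st}(Z)$ is the right side of (8) with $E(F_I^\circ)$ in place of $\#F_I^\circ$ and $uv$ in place of $q$.

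We will use Katz's theorem [Ka]: *two classes in $K_0(\mathrm{Var}_{\mathbb Q})$ with the same point counts over all finite fields of large characteristic have the same $E$-polynomial.* We apply it after clearing denominators.

### 4.3 The specialization at $v=1$

**Proposition 4.3.** $E_{st}(Z;u,1)=(-1)^dE(Y;u,1)$.

*Proof.* Let $\Gamma=\{f_1=\dots=f_k\ne0\}$, with the function $\eta=1/f_1$ and the form $\omega_\Gamma=\omega/\bigwedge_{b\ge2}d\log(f_b/f_1)$. A general fibre of $\eta$, with the form $\omega_\Gamma/d\log\eta$, is a general $(Z^\circ,\pm\omega_Z)$.

As before, choose over the function field of $\mathcal C$ a simple normal crossing compactification of $\Gamma$ that maps to $\overline M\times\mathbb P^1$, and spread it out. Let $\sum m_iE_i$ be the fibre $\eta=0$, and let $F_j$ now denote the horizontal boundary divisors. Let $\nu_i-1$ and $d_j-1$ be the orders of $\omega_\Gamma$ along $E_i$ and $F_j$. By Proposition 4.2, $d_j\ge1$.

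For $I\ne\emptyset$, consider the open stratum of $\bigcap_IE_i\cap\bigcap_{I'}F_j$. Over it, take the product of the punctured normal bundles of the $E_i$ for $i\in I$. Let $V_{I,I'}$ be the hypersurface in this product on which the leading term of $\eta$ equals $1$. Integration over residue discs gives
$$\sum_{m\ge1}q^n\beta(m)x^m=\sum_{I\ne\emptyset,\,I'}\#V_{I,I'}(\mathbb F_q)\prod_{i\in I}\frac{q^{-\nu_i}x^{m_i}}{1-q^{-\nu_i}x^{m_i}}\prod_{j\in I'}\frac{q-1}{q^{d_j}-1}.$$

By (6), the coefficients on the left are polynomial in $m$. For a polynomial $h$, the rational function $\sum_{m\ge1}h(m)x^m$ has value $-h(0)$ at $x=\infty$. Evaluating there and applying Katz's theorem, we obtain
$$\sum_{I'}E(\Psi_{I'})\prod_{j\in I'}\frac{uv-1}{(uv)^{d_j}-1}=(-1)^dE(Y;uv,1),\qquad\Psi_{I'}=\sum_{I\ne\emptyset}(-1)^{|I|-1}[V_{I,I'}].\tag{9}$$

The class $\sum_{I''\supset I'}\Psi_{I''}$ is the motivic nearby fibre of $\eta$ on the smooth projective variety $\bigcap_{I'}F_j$. Its $E$-polynomial is that of the limit mixed Hodge structure ([DL]; [PS, Ch. 11]). The graded pieces of the limit Hodge filtration have the same dimensions as those of a general fibre.

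By inclusion–exclusion, $E(\Psi_{I'};u,1)$ is therefore the value at $(u,1)$ of the $E$-polynomial of the corresponding open stratum in a general fibre. Setting $v=1$ in (9) proves the proposition. ∎

## 5. Weight bounds

The *degree* of a Laurent polynomial in $u,v$ means the largest total degree of its monomials.

**Lemma 5.1.** *If $H^i(V,\bigcup V_b)=0$ for $i<m=\dim V$, then $\langle V;V_1,\dots,V_l\rangle$ has degree at most $m+l$.*

*Proof.* Consider the Mayer–Vietoris spectral sequence
$$\bigoplus_{|B|=s}H^j\Big(\bigcap_BV_b\Big)\Rightarrow H^{s+j}\Big(V,\bigcup V_b\Big).$$
It shows that $H^i(V,\bigcup V_b)$ has weights at least $i-l$. So the Hodge–Euler polynomial $\mathsf e$ of the pair has only monomials of degree at least $m-l$. By Poincaré duality,
$$\langle V;V_1,\dots,V_l\rangle=(-1)^l(uv)^m\,\mathsf e(u^{-1},v^{-1}).\tag{10}$$
The bound follows. ∎

**Proposition 5.2.** *For every $a\in(\mathbb C^\times)^J$, the algebraic de Rham cohomology of $M$ twisted by $e^{a\cdot W}$ is concentrated in degree $n$.*

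*Proof.* Put $W^+=\sum a_\gamma\chi_\gamma(g)$ on $O$ and $W^-=\sum a_\gamma\chi_\gamma(g')$ on $O'$. For $\xi\in\mathfrak n'$, let $\partial_\xi$ be the corresponding vector field on $\mathcal B$. Then $\vartheta(\xi)=\partial_\xi W^-$ is constant. It defines a character of $\mathfrak n'$ that is nonzero on every simple root space.

Let $\mathfrak n'$ act on $\mathbb C[O]$ and on $\mathbb C[O\cap O']$ by
$$\xi\cdot h=\partial_\xi h+\big(\partial_\xi W^+-\vartheta(\xi)\big)h.$$
The cochain complex $C^\bullet(\mathfrak n',\mathbb C[O\cap O'])$ is the twisted de Rham complex of $O\cap O'\cong N_L\times M$. It computes the cohomology in question.

*Step 1: we may replace $\mathbb C[O\cap O']$ by $\mathbb C[O]$.*

Let $\mathcal W=C^\bullet(\mathfrak n',\mathcal D_{\mathcal B})$, where $\xi$ acts by left multiplication by $\partial_\xi-\vartheta(\xi)$. Let $j:O'\to\mathcal B$ be the inclusion. By Cartan's homotopy formula, the cohomology sheaves of the cone of $\mathcal W\to j_*j^*\mathcal W$ are right $\mathcal D$-modules that are $N'$-equivariant with twist $\vartheta$. They are supported outside $O'$.

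Such a module is zero. Indeed, apply Kashiwara's equivalence on an orbit that is open in its support. The stabilizer of the $T$-fixed point of this orbit contains a simple root subgroup of $N'$. The Lie algebra of that subgroup acts on the fibre both locally nilpotently and by a nonzero scalar, so the fibre vanishes.

Thus $\mathcal W\to j_*j^*\mathcal W$ is a quasi-isomorphism of bounded complexes of flat $\mathcal D$-modules. Tensoring with $\mathcal O_Oe^{W^+}$ and taking sections on the affine variety $O$ completes the step.

*Step 2: $H^i(\mathfrak n',\mathbb C[O])=0$ for $i\ne n$.*

We use the filtration from Kostant's theory of Whittaker modules [Kos]. Grade $\mathbb C[O]=\mathbb C[N]$ by height. Give the dual of a root vector of $\mathfrak n_L$ of height $h$ the degree $h$. Give the dual of a root vector of $\mathfrak u^-$ of height $-h$ the degree $h-1$. This defines an exhaustive filtration of the cochain complex that is bounded below.

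For $\xi\in\mathfrak n_L$ we have $\partial_\xi W^+=\vartheta(\xi)$. For $\xi\in\mathfrak u^-$, the terms of the differential coming from $\partial_\xi$, from $\vartheta(\xi)$ and from brackets within $\mathfrak u^-$ lower the degree. All other terms preserve it.

The associated graded complex is therefore the $\mathfrak n_L$-cochain complex with values in the Koszul complex of the $n$ functions
$$\partial_\xi W^+(g)=\pm\langle\operatorname{Ad}(g)f,\xi\rangle,$$
where $\xi$ runs through a basis of $\mathfrak u^-$ and $f$ is as in Lemma 3.1. By that lemma, their zero scheme $\Sigma\subset N$ has support $N_L$, which has codimension $n$. So the Koszul cohomology is $\mathbb C[\Sigma]$, in degree $n$.

The scheme $\Sigma$ is stable under left multiplication by $N_L$, so $\Sigma\cong N_L\times(\Sigma\cap U)$. Hence $\mathbb C[\Sigma]$ has no higher $\mathfrak n_L$-cohomology. The associated graded complex is thus exact outside degree $n$, and so is the original complex. ∎

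**Proposition 5.3.** *For general $c$, the sum $N_A(q)$ is the point count of a class in $K_0(\mathrm{Var}_{\mathbb Q})$. Its $E$-polynomial $\mathbf N(A)$ depends only on $X^A$ and $(\lambda_b|_{X^A})_{b\notin A}$, and has degree at most $\dim X^A+k-|A|$.*

*Proof.* We have $N_{[k]}=1$. In the other cases we may replace $X$ by $X^A$, and so assume that $A=\emptyset$ and $k\ge1$.

The $\delta_\gamma$ generate $\operatorname{Pic}X$. Choose integers $n_{\gamma b}$ with $\sum_\gamma n_{\gamma b}\delta_\gamma=\lambda_b$ and $\sum_bn_{\gamma b}=1$, and choose $a$ with $[a]=\zeta(c)$. On $M\times\mathbb G_m^k$, put
$$\Phi_0=\sum_\gamma a_\gamma\Big(\prod_bs_b^{n_{\gamma b}}\Big)W_\gamma,\qquad\Phi=\Phi_0-\sum_bs_b.$$
Then $N_\emptyset(q)=\sum\psi_0(\Phi)$, and $\Phi$ is homogeneous of degree one in $s$. Let $V=\{s_1=1\}$ and $V_1=V\cap\{\Phi=0\}$. Summing over the scaling of $s$ gives
$$N_\emptyset(q)=q\,\#V_1-\#V.$$
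Replacing $\sum s_b$ by $\sum y_bs_b$ amounts to rescaling $s$ and changing $a$. So for general $a$, Bertini's theorem shows that $V_1$ is a smooth hypersurface, and $\mathbf N(\emptyset)=\langle V;V_1\rangle$.

Let $\mathcal K$ be the holonomic direct image of $e^{\Phi_0}$ on $\mathbb G_m^k$. By Proposition 5.2 and base change, all its $!$-fibres lie in degree $k$. By the cosupport criterion, $\mathcal K$ lies in degrees $\ge0$. Direct image to $\mathbb A^k$ and Fourier transform are exact. Taking a general fibre of the transform, we find that for general $a$ the de Rham cohomology of $M\times\mathbb G_m^k=V\times\mathbb G_m$, twisted by $e^\Phi$, vanishes below degree $n+k$.

This cohomology in degree $i+1$ is $H^i(V,V_1)$. Indeed, the direct image of $e^{sy}$ under $\mathbb G_m\times\mathbb A^1\to\mathbb A^1$ is the $!$-extension of the trivial connection on $y\ne0$, and $\Phi|_V$ is transversal to $0$ (compare [DMSS]). Thus $H^i(V,V_1)=0$ for $i<n+k-1=\dim V$, and Lemma 5.1 applies. ∎

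## 6. Proof of Theorem A

By Proposition 4.2, it remains to prove (1). We combine the duality argument of Danilov–Khovanskii [DK] with a factorization modelled on Stanley's local $h$-vectors [St].

For $A\subset A'\subset[k]$, let $X_{A,A'}$ be the fibre of $X_{A'}\to X_A$. Let $Y_{A,A'}$ be the intersection in it of general divisors $Y_b$ of class $\lambda_b$, for $b\in A'\smallsetminus A$. Put
$$e(A,A')=\dim X_{A,A'}+|A'\smallsetminus A|.$$
This function is additive along chains.

We work in the incidence algebra of the subsets of $[k]$, with product
$$(\mathbf x*\mathbf y)(A,A')=\sum_{A\subset B\subset A'}\mathbf x(A,B)\,\mathbf y(B,A').$$
Entrywise multiplication by $(-1)^e$, $u^e$ or $v^e$ is an automorphism of this algebra. Call $\mathbf x$ *self-dual* if $\mathbf x(u,v)=(uv)^e\,\mathbf x(u^{-1},v^{-1})$. Products and inverses of self-dual elements are self-dual.

Define three elements, each with diagonal entries $1$:
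$$\mathbf X(A,A')(q)=\sum_i b_{2i}(X_{A,A'})q^i,$$
$$\mathbf T(A,A')=\langle X_{A,A'};(Y_b)_{b\in A'\smallsetminus A}\rangle,\qquad\mathbf Y(A,A')=(uv)^{|A'\smallsetminus A|}E(Y_{A,A'}).$$

**The side of $Y$.** Expand $\prod_b(uv\,1_{Y_b})=\prod_b\big((uv\,1_{Y_b}-1)+1\big)$. The maps $X_{A,A'}\to X_{A,B}$ are Zariski locally trivial with fibre $X_{B,A'}$, so
$$\mathbf Y=\mathbf T*\mathbf X(uv).$$
The element $\mathbf Y$ is self-dual, by Poincaré duality. The sum of the $Y_b$ is ample on $X_{A,A'}$, so their complement is affine. Lemma 5.1 then gives $\deg\mathbf T\le e$.

There is a factorization $\mathbf X=\mathbf g*\mathbf h$, with diagonal entries $1$, such that $\mathbf h(q)=q^e\mathbf h(q^{-1})$ and $\deg_q\mathbf g<e/2$ off the diagonal. To construct it, induct on the interval. At each step $\mathbf g(A,A')+\mathbf h(A,A')$ is prescribed, and every Laurent polynomial splits uniquely in the required way.

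Put
$$\mathbf P=\mathbf T*\mathbf g(uv)=\mathbf Y*\mathbf h(uv)^{-1}.$$
The first expression has degree at most $e$, and the second is self-dual. So $\mathbf P$ is homogeneous of degree $e$. It is also symmetric in $u$ and $v$. Hence
$$u^e\mathbf P(u^{-1},v)=\mathbf P(1,uv)=\mathbf P(uv,1).$$
It follows that
$$\mathbf Z':=(-u)^e\mathbf Y(u^{-1},v)=\big[(-1)^e\mathbf T(uv,1)\big]*\mathbf N',\tag{11}$$
where
$$\mathbf N'=\big[(-1)^e\mathbf g(uv)\big]*\big[(-u)^e\mathbf h(v/u)\big].$$
The element $\mathbf Z'$ is self-dual, and $\deg\mathbf N'\le e$.

**The side of $Z$.** Let $Z^A$ be a general mirror for $X^A$ with the decomposition $(\lambda_b)_{b\notin A}$, and let $Z^{[k]}$ be a point. Put
$$\mathbf Z(A)=(uv)^{k-|A|}E_{st}(Z^A).$$
Apply (5), (8), Proposition 5.3 and Katz's theorem to $X^A$. This gives
$$\mathbf Z(A)=\sum_{B\supset A}(-1)^{e(A,B)}\,\mathbf T(A,B)(uv,1)\;\mathbf N(B).\tag{12}$$
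In particular, $\mathbf Z(A)$ is a polynomial.

**Comparison.** We prove by downward induction on $A$ that
$$\mathbf N(A)=\mathbf N'(A,[k])\qquad\text{and}\qquad\mathbf Z(A)=\mathbf Z'(A,[k]).$$
Both are clear for $A=[k]$. Otherwise, write $e=e(A,[k])$. By (11), (12) and the induction hypothesis,
$$\mathbf Z(A)-\mathbf Z'(A,[k])=\mathbf N(A)-\mathbf N'(A,[k])=:\mathcal E.$$

The right side has degree at most $e$, by Proposition 5.3. The left side is self-dual, by Poincaré duality for stringy $E$-functions [Ba, Theorem 3.7]. So $\mathcal E$ is homogeneous of degree $e$.

Proposition 4.3, applied to $X^A$, gives $\mathcal E(u,1)=0$. A homogeneous Laurent polynomial that vanishes at $v=1$ is zero. This completes the induction.

For $A=\emptyset$, the equality $\mathbf Z(\emptyset)=\mathbf Z'(\emptyset,[k])$ is (1) multiplied by $(uv)^k$. This proves Theorem A. ∎

*Proof of Corollary C.* Take case (I) with $k=1$. The pair $(V,V_1)$ of Proposition 5.3 is then $(M,\{a\cdot W=1\})$. Its cohomology vanishes below degree $n$ by the proof of that proposition. It vanishes above degree $n$ because both varieties are affine.

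We have just shown that
$$\langle V;V_1\rangle=(-1)^{n+1}\big(\mathbf g(uv)+u^{n+1}\mathbf h(v/u)\big),$$
where $\mathbf g+\mathbf h$ is the Poincaré polynomial of $X$. At $v=1$ this equals $(-1)^{n+1}\sum_j b_{2j}(X)u^j$. Formula (10) and Poincaré duality for $X$ give the result. ∎

## References

[Ba] V. Batyrev, *Stringy Hodge numbers of varieties with Gorenstein canonical singularities*, in Integrable Systems and Algebraic Geometry, World Scientific, 1998.

[BB] V. Batyrev, L. Borisov, *Mirror duality and string-theoretic Hodge numbers*, Invent. Math. 126 (1996).

[BCKS1] V. Batyrev, I. Ciocan-Fontanine, B. Kim, D. van Straten, *Conifold transitions and mirror symmetry for Calabi–Yau complete intersections in Grassmannians*, Nuclear Phys. B 514 (1998).

[BCKS2] V. Batyrev, I. Ciocan-Fontanine, B. Kim, D. van Straten, *Mirror symmetry and toric degenerations of partial flag manifolds*, Acta Math. 184 (2000).

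[Bo] L. Borisov, *Towards the mirror symmetry for Calabi–Yau complete intersections in Gorenstein toric Fano varieties*, arXiv:alg-geom/9310001.

[Br] M. Brion, *Lectures on the geometry of flag varieties*, arXiv:math/0410240.

[Ch] C. H. Chow, *The $D_\hbar$-module mirror conjecture for flag varieties*, arXiv:2311.15523.

[DK] V. Danilov, A. Khovanskii, *Newton polyhedra and an algorithm for computing Hodge–Deligne numbers*, Math. USSR Izv. 29 (1987).

[DL] J. Denef, F. Loeser, *Motivic Igusa zeta functions*, J. Algebraic Geom. 7 (1998).

[DMSS] A. Dimca, F. Maaref, C. Sabbah, M. Saito, *Dwork cohomology and algebraic $D$-modules*, Math. Ann. 318 (2000).

[GS] A. Goncharov, L. Shen, *Geometry of canonical bases and mirror symmetry*, Invent. Math. 202 (2015).

[GWZ] M. Groechenig, D. Wyss, P. Ziegler, *Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration*, Invent. Math. 221 (2020).

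[Ha] A. Harder, *Hodge numbers of Landau–Ginzburg models*, arXiv:1708.01174.

[HL] A. Harder, S. Lee, *Irregular Hodge numbers of stacky Clarke mirror pairs*, arXiv:2408.09016.

[Ka] N. Katz, appendix to T. Hausel, F. Rodriguez-Villegas, *Mixed Hodge polynomials of character varieties*, Invent. Math. 174 (2008).

[KKP] L. Katzarkov, M. Kontsevich, T. Pantev, *Bogomolov–Tian–Todorov theorems for Landau–Ginzburg models*, J. Differential Geom. 105 (2017).

[Ko] J. Kollár, *Singularities of the Minimal Model Program*, Cambridge University Press, 2013.

[Kos] B. Kostant, *On Whittaker vectors and representation theory*, Invent. Math. 48 (1978).

[LT] T. Lam, N. Templier, *The mirror conjecture for minuscule flag varieties*, arXiv:1705.00758.

[MP] A. Moy, G. Prasad, *Unrefined minimal $K$-types for $p$-adic groups*, Invent. Math. 116 (1994).

[MR] B. Marsh, K. Rietsch, *The B-model connection and mirror symmetry for Grassmannians*, Adv. Math. 366 (2020).

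[MW] C. Mœglin, J.-L. Waldspurger, *Modèles de Whittaker dégénérés pour des groupes $p$-adiques*, Math. Z. 196 (1987).

[NR] K. Nelsen, A. Ram, *Kostka–Foulkes polynomials and Macdonald spherical functions*, in Surveys in Combinatorics 2003, Cambridge University Press.

[PS] C. Peters, J. Steenbrink, *Mixed Hodge Structures*, Springer, 2008.

[QSS] Y. Qin, C. Sevenheck, P. Spacek, *Irregular Hodge numbers of Frenkel–Gross connections*, arXiv:2412.05849.

[Ri] K. Rietsch, *A mirror symmetric construction of $qH_T^*(G/P)_{(q)}$*, Adv. Math. 217 (2008).

[Ru] J. Rusinko, *Equivalence of mirror families constructed from toric degenerations of flag varieties*, Transform. Groups 13 (2008).

[S] C. Steinert, *Reflexivity of Newton–Okounkov bodies of partial flag varieties*, arXiv preprint, 2019.

[St] R. Stanley, *Subdivisions and local $h$-vectors*, J. Amer. Math. Soc. 5 (1992).
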